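\documentclass[a4paper,11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbB}{\mathbb B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\ZFC}{\mathsf{ZFC}}
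\newcommand{\OCA}{\mathsf{OCA}}

\title[Calkin algebras of $\ell_p$- and $L_p$-spaces]{On isomorphisms between Calkin algebras of $\ell_p$- and $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming the open coloring axiom, we show that every isomorphism between Calkin algebras of $c_0$ or of complemented subspaces of $L_p$, $1<p<\infty$, is induced by a Fredholm operator. Under the continuum hypothesis, each of these algebras has outer automorphisms.
\end{abstract}

\maketitle

\section{Introduction}

The Calkin algebra $\cQ(X)=\cB(X)/\cK(X)$ of a Banach space $X$ is the algebra in which Fredholm theory takes place. By a theorem of Eidelheit \cite{Ei}, every isomorphism $\cB(X)\to\cB(Y)$ is conjugation by an isomorphism $X\to Y$. The proof rests on rank one operators, all of which vanish in the quotient. No such theorem holds for arbitrary Calkin algebras, since the spaces of Argyros and Haydon \cite{AH} all have $\cQ(X)=\bbC$.

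For Hilbert space, Brown, Douglas and Fillmore \cite{BDF} asked whether all automorphisms of the Calkin algebra are inner. The answer depends on the axioms of set theory. Phillips and Weaver \cite{PW} constructed outer automorphisms from the continuum hypothesis $\CH$, and Farah \cite{Fa} showed that there are none under Todor\v{c}evi\'c's open coloring axiom $\OCA$. Rigidity under forcing axioms has since been extended to coronas of separable $\mathrm C^*$-algebras \cite{MV,Vi}, and the same dichotomy is put forward for general Borel quotients in \cite{FGVV}. These theorems concern $\mathrm C^*$-algebras. We know of no earlier answer to the question of Brown, Douglas and Fillmore for $c_0$, or for $\ell_p$ or $L_p$ with $p\neq2$.

This note answers it for $c_0$ and for every infinite-dimensional complemented subspace of $L_p=L_p[0,1]$, $1<p<\infty$. We use $\OCA$ in its usual form. It says that an open graph on a separable metrizable space either has an uncountable clique or is covered by countably many independent sets. It is consistent relative to $\ZFC$, and it implies that any $\aleph_1$ functions in $\bbN^\bbN$ have a common upper bound for eventual domination $\leq^*$, see \cite{To}.

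Our main result, Theorem~\ref{th.main}, says that under $\OCA$ every algebra isomorphism between the Calkin algebras of two such spaces comes from a Fredholm operator. Thus all automorphisms are inner, and $\cQ(X)$ determines $X$ up to isomorphism. Under $\CH$ each of these algebras has outer automorphisms (Theorem~\ref{th.CH}). For each of the spaces, the question is therefore independent of $\ZFC$.

Our plan resembles the one by which De Bondt and Thom \cite{DT} determine the isomorphisms between metric reduced products of symmetric groups. One finds the coordinates, lifts the map to one of product form, and then identifies it in each coordinate by means of stability and surjectivity. Our reduced product is $\prod_n\cB(\ell_p^n)/\bigoplus_n\cB(\ell_p^n)$, viewed inside $\cQ(\ell_p)$. Two obstacles appear.

First, the dimension-free stability theorems behind \cite{DT,DT2,Fa} come from groups, and for $p\neq2$ the isometries of $\ell_p^n$ are too few to control its operators. We avoid such a theorem by moving each block so far out that stability in a fixed dimension suffices. Second, the block diagonal operators on $L_p$ do not form a reduced product. We recover $L_p$ instead from the operators $\ell_p\to L_p$, regarded modulo compact operators as a module over $\cQ(\ell_p)$.

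The set-theoretic tools are adapted from earlier work. The coloring and the stabilizers in Section~\ref{sec.coord} go back to Shelah \cite{Sh} and Veli\v{c}kovi\'c \cite{Ve}, and we follow their treatment by Farah \cite{Fa,Fa2}. The reduction to block diagonal operators, the use of isometries to move blocks, and the method of proof of Theorem~\ref{th.CH} are also taken from \cite{Fa}.

\section{The basic setup}

\subsection{Calkin algebras and metric reduced products}

Scalars are complex. Isomorphisms of algebras are linear but are not assumed continuous. We write $\cQ(X,Y)=\cB(X,Y)/\cK(X,Y)$, and $[T]$ for the class of $T$. Let $\cS$ consist of $c_0$ and the spaces $\ell_p$, $1<p<\infty$. Let $\cC$ consist of $c_0$ and the infinite-dimensional complemented subspaces of the spaces $L_p$, $1<p<\infty$.

Let $Z$ be a member of $\cS$ with its unit vector basis $(e_n)$, or $L_p$ with the Haar basis. These bases are unconditional and shrinking. For $A\subseteq\bbN$, let $P_A$ be the coordinate projection and $Z_A$ its range, and put $P_m=P_{[0,m)}$. Block sequences may have zero terms. We use the following classical facts, see \cite{AK,GMF,KP,Pe}.

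\begin{itemize}
\item[(B1)] The space $\cK(Z)$ is separable, and $\|k-P_mkP_m\|\to0$ for $k\in\cK(Z)$. An operator defined on $Z$ is compact if and only if it maps bounded block sequences to null sequences. Every weakly null sequence has a subsequence which differs from a block sequence by an absolutely summable sequence.
\item[(B2)] For $X\in\cS$ the algebra $\cQ(X)$ is simple, and every infinite-dimensional complemented subspace of $X$ is isomorphic to $X$.
\item[(B3)] An infinite-dimensional complemented subspace of $L_p$ is either isomorphic to $\ell_2$ or contains a complemented copy of $\ell_p$.
\end{itemize}

A \emph{partition} $E=(E_k)_k$ is always a partition of $\bbN$ into consecutive nonempty finite intervals, called blocks. For $X\in\cS$, let $\cD[E]$ be the algebra of operators $\bigoplus_ka_k$, where $a_k\in\cB(X_{E_k})$ and $\sup_k\|a_k\|<\infty$. We have
\[
\Bigl\|\Bigl[\bigoplus_ka_k\Bigr]\Bigr\|=\limsup_k\|a_k\|,
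\]
so the image of $\cD[E]$ in $\cQ(X)$ is the metric reduced product of the algebras $\cB(X_{E_k})$.

For a partition $H$, let $H^0$ have the blocks $H_{2n}\cup H_{2n+1}$, and let $H^1$ have the blocks $H_0$ and $H_{2n+1}\cup H_{2n+2}$. Let $\cN$ be the set of nondecreasing $g\colon\bbN\to\bbN$ with $g(i)\geq i$. We call $H$ \emph{adapted} to $g$ if $[i,g(i)]\subseteq H_n\cup H_{n+1}$ whenever $i\in H_n$. Any partition that grows fast enough is adapted to $g$. We fix a nonprincipal ultrafilter $\cU$ on $\bbN$.

\begin{lemma}\label{lem.tri}
For $T\in\cB(Z)$ there is a partition $H$ with $[T]=[T_{-1}+T_0+T_1]$, where $T_s=\sum_nP_{H_{n+s}}TP_{H_n}$ is bounded. If $Z\in\cS$, then $[T]$ is the sum of a class from $\cD[H^0]$ and a class from $\cD[H^1]$.
\end{lemma}

\begin{proof}
Choose $H_n=[m_n,m_{n+1})$ recursively so that $(1-P_{m_{n+2}})TP_{H_n}$ and $P_{H_n}T(1-P_{m_{n+2}})$ have norm at most $2^{-n}$. The sum of all these operators is compact, and subtracting it from $T$ leaves $T_{-1}+T_0+T_1$. With $D_\zeta=\sum_n\zeta^nP_{H_n}$, the operator $T_s$ is the average of $\zeta^{-s}D_\zeta TD_\zeta^{-1}$ over the unit circle, so it is bounded. For the last claim, assign each summand $P_{H_{n+s}}TP_{H_n}$ to a block of $H^0$ or $H^1$ that supports it.
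\end{proof}

The next lemma is the analogue for $\cS$ of a theorem of Johnson and Parrott \cite{JP}.

\begin{lemma}\label{lem.JP}
Let $X\in\cS$. If $[T]\in\cQ(X)$ commutes with every $[P_A]$, then $T$ is diagonal modulo $\cK(X)$.
\end{lemma}

\begin{proof}
We may assume that the diagonal of $T$ is zero. If $T$ is not compact, there are $c>0$ and disjoint finite intervals $I_n$ with $\|P_{I_n}TP_{I_n}\|\geq c$. The average of $P_ATP_{I_n\setminus A}$ over all $A\subseteq I_n$ is $\frac14P_{I_n}TP_{I_n}$. Hence some $A_n\subseteq I_n$ has $\|P_{A_n}TP_{I_n\setminus A_n}\|\geq c/4$. For $A=\bigcup_nA_n$ the operator $P_AT(1-P_A)$ is then not compact, a contradiction.
\end{proof}

\subsection{Trivial isomorphisms}

By Atkinson's theorem, $U\in\cB(X,Y)$ is Fredholm if and only if $[U]$ has an inverse in $\cQ(Y,X)$.

\begin{definition}
An isomorphism $\Phi\colon\cQ(X)\to\cQ(Y)$ is \emph{trivial} if there is a Fredholm operator $U\colon X\to Y$ with $\Phi[T]=[U][T][U]^{-1}$ for all $T\in\cB(X)$.
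\end{definition}

For $X=Y$, trivial means inner. The operator $U$ need not be invertible, as the unilateral shift on $\ell_p$ shows.

\section{Proof of the main result}

\subsection{Isomorphisms of product form}

This subsection is in $\ZFC$. Here and in Section~\ref{sec.coord}, let $X,Y\in\cS$ and let $\Phi\colon\cQ(X)\to\cQ(Y)$ be an isomorphism. An epimorphism between Banach algebras with semisimple range is continuous \cite{Jo}, so $\Phi$ is bounded by (B2). Fix the partition $(I_n)_n$ with $|I_n|=n+1$.

\begin{definition}
We say that $\Phi$ is \emph{of product form} on an infinite set $A\subseteq\bbN$ if there are pairwise disjoint finite intervals $J_n$, $n\in A$, and uniformly bounded maps $\alpha_n$ from the unit ball of $\cB(X_{I_n})$ to $\cB(Y_{J_n})$, such that $\alpha_n(0)=0$ and
\[
\Phi\Bigl[\bigoplus_{n\in A}a_n\Bigr]=\Bigl[\bigoplus_{n\in A}\alpha_n(a_n)\Bigr]
\]
for every sequence of contractions $a_n\in\cB(X_{I_n})$.
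\end{definition}

The maps $\alpha_n$ need be neither linear nor multiplicative. We correct them only on corners of a fixed size. Let $M_k=\cB(X_{[0,k)})$, with matrix units $e_{ij}$. For $a\in M_k$ and $n\geq k$, let $a^{(n)}$ be the copy of $a$ in the upper left corner of $\cB(X_{I_n})$.

\begin{lemma}\label{lem.stab}
Let $\Phi$ be of product form on $A$ and fix $k\geq1$. There are homomorphisms $\rho_n\colon M_k\to\cB(Y_{J_n})$, $n\in A$, such that
\[
\lim_{n\in A}\ \sup_{\|a\|\leq1}\|\rho_n(a)-\alpha_n(a^{(n)})\|=0.
\]
\end{lemma}

\begin{proof}
The map $\phi(a)=\Phi[\bigoplus_{n\in A,\,n\geq k}a^{(n)}]$ is a homomorphism from $M_k$ to the reduced product of the algebras $\cB(Y_{J_n})$. By holomorphic functional calculus, $\phi(e_{11})$ lifts to a bounded sequence $q$ of idempotents. Lift $\phi(e_{i1})$ and $\phi(e_{1i})$ to bounded sequences $u_i=u_iq$ and $v_i=qv_i$.

The $k\times k$ matrix $(v_iu_j)$ differs from $(\delta_{ij}q)$ by a null sequence. So in all but finitely many coordinates it is invertible over the corner cut out by $q$. Discard the other coordinates and multiply the column $(v_i)$ by the inverse matrix. This changes the $v_i$ by null sequences and achieves $v_iu_j=\delta_{ij}q$. Now $e_{ij}\mapsto u_iv_j$ defines uniformly bounded homomorphisms $\rho_n$, and $\rho_n(a)-\alpha_n(a^{(n)})\to0$ for each contraction $a$.

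If the convergence were not uniform, it would fail along contractions $a_n$, with $n$ in an infinite subset of $A$, and we could assume $a_n\to a$. Along this subset $\rho_n(a_n)-\rho_n(a)\to0$. Product form gives $\alpha_n(a_n^{(n)})-\alpha_n(a^{(n)})\to0$ as well, a contradiction.
\end{proof}

As in \cite{DT}, surjectivity now rules out multiplicities.

\begin{proposition}\label{prop.local}
Suppose that each of $\Phi$ and $\Phi^{-1}$ is of product form on some infinite set. Then $X=Y$, and for every partition $E$ there is an invertible $u\in\cQ(X)$ with $\Phi[a]=u[a]u^{-1}$ for all $a\in\cD[E]$.
\end{proposition}

\begin{proof}
Fix $E$. Apply Lemma~\ref{lem.stab} to each size $|E_k|$ in turn, and choose $n_0<n_1<\cdots$ in $A$ so that the error at $n_k$ is below $2^{-k}$. Let $W$ be the isometry of $X$ that moves the basis vectors indexed by $E_k$, in order, to the beginning of $I_{n_k}$. Let $W'$ be its left inverse that kills the other basis vectors. We obtain uniformly bounded homomorphisms $\rho_k\colon\cB(X_{E_k})\to\cB(Y_{J_{n_k}})$ with
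\begin{equation}\label{eq.rho}
\Phi[WaW']=\Bigl[\bigoplus_k\rho_k(a_k)\Bigr]\qquad\text{for } a=\bigoplus_ka_k\in\cD[E].
\end{equation}

Put $q_k=\rho_k(e_{11})$. We claim that $q_k$ has rank one for all large $k$. Since $\Phi$ is injective, $q_k\neq0$ for large $k$. Suppose that the rank is at least two for $k$ in an infinite set $S$. For $k\in S$ take a unit vector $y_k$ in the range of $q_k$, and a norm one functional $f_k$ on that range with $f_k(y_k)=0$. Put $t_k(y)=f_k(q_ky)y_k$ and $t=\bigoplus_{k\in S}t_k$. Then $1\leq\|t_k\|\leq\|q_k\|$ and $t_k=q_kt_kq_k$.

Let $N=\{\min I_{n_k}:k\in\bbN\}$. By \eqref{eq.rho}, $\Phi^{-1}[t]$ lies in the corner of $[P_N]$ and commutes with $[P_B]$ for $B\subseteq N$. Hence it commutes with all $[P_B]$, and by Lemma~\ref{lem.JP} it is the class of a diagonal operator supported on $N$. Applying \eqref{eq.rho} again, we find scalars $\lambda_k$ with $\|t_k-\lambda_kq_k\|\to0$ along $S$. Evaluation at $y_k$ gives $\lambda_k\to0$, so $\|t_k\|\to0$. This contradiction proves the claim.

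For large $k$ write $q_k(y)=f(y)y_0$ with $\|y_0\|=1$ and $f(y_0)=1$. Let $e$ be the first basis vector of $X_{E_k}$ and $e^*$ its coordinate functional. Write $\xi\otimes x$ for the operator $v\mapsto\xi(v)x$. Define $u_k\colon X_{E_k}\to Y_{J_{n_k}}$ and $v_k\colon Y_{J_{n_k}}\to X_{E_k}$ by
\[
u_kx=\rho_k(e^*\otimes x)y_0,\qquad \xi(v_ky)=f\bigl(\rho_k(\xi\otimes e)y\bigr)\quad(\xi\in X_{E_k}^*).
\]
These operators are uniformly bounded, $v_ku_k=1$, and $\rho_k(a)=u_kav_k$. For the remaining $k$ put $u_k=v_k=0$.

Taking $E$ with $|E_k|\to\infty$, we see that the spaces $X_{[0,m)}$ embed uniformly in $Y$. The same holds with $X$ and $Y$ interchanged, so $X$ and $Y$ have the same types and cotypes. The best type and cotype of $\ell_p$ are $\min(p,2)$ and $\max(p,2)$, and $c_0$ has no finite cotype. Hence $X=Y$.

Consequently, for any $E$, the operators $U=\bigoplus_ku_k$ and $V=\bigoplus_kv_k$ are bounded. We have $[VU]=1$ and $\Phi[WaW']=[UaV]$ for $a\in\cD[E]$. Put $u=\Phi[W']\,[U]$ and $v=[V]\,\Phi[W]$. Then $\Phi[a]=u[a]v$ on $\cD[E]$. In particular $uv=1$, and $vu=[V]\,\Phi[WW']\,[U]=[VUVU]=1$.
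\end{proof}

\subsection{Finding the coordinates}\label{sec.coord}

Choose a finite $2^{-n}$-dense subset $F_n$ of the unit ball of $\cB(X_{I_n})$ that contains $0$ and $1$. For $A\subseteq\bbN$, let $\bbF_A$ be the compact space of all $x\in\prod_nF_n$ that vanish outside $A$. We regard its elements as block diagonal operators. We write $x|A$ for the truncation of $x$ to $A$, and $1_A$ for the truncation of the identity.

Put $C=\|\Phi\|+1$ and let $\bbB$ be the closed ball of radius $C$ in $\cB(Y)$. For $x\in\bbF_\bbN$ choose $\hat x\in\bbB$ with $[\hat x]=\Phi[x]$. We write $\hat A$ for the lift chosen for $1_A$.

Bounded subsets of $\cB(Y)$ carry the \emph{strict topology}, given by the seminorms $\|Tk\|+\|kT\|$ for $k\in\cK(Y)$. By (B1) it suffices to take $k=P_m$, and $\bbB$ is Polish. On bounded sets multiplication is continuous, the norm is lower semicontinuous, and $T\mapsto\|[T]\|$ is Borel. We also use the metric
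\[
d(S,T)=\sum_{i,j}2^{-i-j}\,|e_i^*((S-T)e_j)|.
\]
It is totally bounded on $\bbB$ and induces the weak operator topology there.

We need three facts from descriptive set theory, see \cite[21.6, 18.1, 29.22]{Ke}. Analytic sets have the Baire property. An analytic relation with nonempty sections has a Baire measurable selector. If $R$ is an analytic relation, then the set of $x$ whose section $R_x$ is comeager is analytic.

\begin{lemma}\label{lem.cat}
Let $A$ be infinite and let $G\subseteq\bbF_A$ be comeager in some nonempty open set. There are an infinite $A'\subseteq A$ and $t\in\bbF_{A\setminus A'}$ with $t+\bbF_{A'}\subseteq G$.
\end{lemma}

\begin{proof}
The set $G$ contains the intersection of a basic open set with dense open sets $O_0,O_1,\dots$. Start $t$ with a finite pattern that fixes the basic open set. At step $i$, put the next coordinate of $A$ into $A'$. There are finitely many ways to fill the coordinates put into $A'$ so far. Extend $t$ by a finite pattern so that, for each of them, all continuations lie in $O_i$.
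\end{proof}

\begin{lemma}\label{lem.approx}
Assume $\OCA$. For every $\varepsilon>0$ and infinite $N\subseteq\bbN$ there are an infinite $B\subseteq N$ and an analytic set $S\subseteq\bbF_B\times\bbB$ such that, for all $(x,T)\in\bbF_B\times\bbB$,
\[
[T]=\Phi[x]\quad\Longrightarrow\quad(x,T)\in S\quad\Longrightarrow\quad\|[T]-\Phi[x]\|\leq\varepsilon.
\]
\end{lemma}

\begin{proof}
Put $\gamma=\varepsilon/(2C)$ and identify $N$ with the binary tree. Let $\cX$ be the set of pairs $(A,x)$, where $A$ is an infinite subset of a branch $\sigma(A)$ and $x\in\bbF_A$. The map $(A,x)\mapsto(\sigma(A),A,x,\hat A,\hat x)$ gives $\cX$ a separable metrizable topology.

Call $\xi=(A,x)$ and $\eta=(B,y)$ \emph{linked} if $\sigma(A)\neq\sigma(B)$ and $x,y$ agree on $A\cap B$. This is an open condition. Put
\[
\delta(\xi,\eta)=\|\hat x(\hat B-\hat A)-\hat A(\hat y-\hat x)\|.
\]
Join $\xi$ and $\eta$ by an edge if they are linked and $\max\{\delta(\xi,\eta),\delta(\eta,\xi)\}>\gamma$. The resulting graph is open.

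\emph{Step 1: there is no uncountable clique.} Suppose there is one. Its members are pairwise linked, so there is $z\in\bbF_N$ with $z|A=x$ for every member $\xi=(A,x)$. The operators $k_\xi=\hat x-\hat A\hat z$ and $l_\xi=\hat x-\hat z\hat A$ are compact. For members $\xi$ and $\eta=(B,y)$, substitution gives
\[
\delta(\xi,\eta)=\|k_\xi(\hat B-\hat A)-\hat A(l_\eta-l_\xi)\|.
\]
The space $\cK(Y)\times\cK(Y)\times\bbB$ is separable and metrizable. So there are members $\xi$ and $\eta_i=(B_i,y_i)\neq\xi$ with $(k_{\eta_i},l_{\eta_i},\hat B_i)\to(k_\xi,l_\xi,\hat A)$. Then both $\delta(\xi,\eta_i)$ and $\delta(\eta_i,\xi)$ tend to $0$, a contradiction.

By $\OCA$ we have $\cX=\bigcup_n\cX_n$, where $\delta\leq\gamma$ on linked pairs from the same $\cX_n$.

\emph{Step 2: countably many Borel approximations.} For $m\geq1$, total boundedness of $d$ gives a finite set $D_{n,m}\subseteq\cX_n$ with the following property. For each $(A,x)\in\cX_n$ there is $(B,y)\in D_{n,m}$ that agrees with $(A,x)$ below $m$ and satisfies $d(\hat A,\hat B)<1/m$ and $d(\hat x,\hat y)<1/m$.

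Put $D_n=\bigcup_mD_{n,m}$ and take a branch $\sigma$ that is used by no member of $\bigcup_nD_n$. Choose $1\leq m_0<m_1<\cdots$ so that $\sigma$ meets each $[m_i,m_{i+1})$, and so that $\sigma\cap B\subseteq[0,m_{i+1})$ whenever $n\leq i$ and $(B,y)\in D_{n,m_i}$. From now on let
\[
A=\sigma\cap\bigcup_{i\text{ odd}}[m_i,m_{i+1}).
\]
Let $R_n$ be the Borel set of all $(x,T)\in\bbF_A\times\bbB$ such that for every $m\geq1$ some $(B,y)\in D_n$ is linked with $(A,x)$ and satisfies $d(\hat A,\hat B)<1/m$ and $d(T,\hat y)<1/m$.

Suppose $(A,x)\in\cX_n$. For even $i\geq n$, its approximant $(B,y)\in D_{n,m_i}$ has $A\cap B\subseteq[0,m_i)$, so it is linked with $(A,x)$. Hence $(x,\hat x)\in R_n$. Moreover, if $(x,T)\in R_n$, then taking a weak operator limit in $\|\hat x(\hat B-\hat A)-\hat A(\hat y-\hat x)\|\leq\gamma$ gives $\|\hat A(T-\hat x)\|\leq\gamma$.

For $B\subseteq A$, call $x\in\bbF_A$ \emph{$(n,B)$-good} if the section $(R_n)_x$ is nonempty and every $T$ in it satisfies
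\[
\|[\hat BT]-\Phi[x|B]\|\leq C\gamma.
\]
We have $[\hat B\hat A]=[\hat B]$ and $[\hat B\hat x]=\Phi[x|B]$. So if $(A,x)\in\cX_n$, then $x$ is $(n,B)$-good for every $B\subseteq A$.

\emph{Step 3: one approximation suffices.} We try to construct infinite sets $A=A_0\supseteq A_1\supseteq\cdots$ and elements $t_n\in\bbF_{A\setminus A_n}$, starting with $t_0=0$. At stage $n$, split $A_n$ into infinite sets $B$ and $B'$. For $x\in\bbF_B$ put
\[
G_x=\{y\in\bbF_{B'}:t_n+x+y\text{ is $(n,B)$-good}\}.
\]
This is the intersection of an analytic and a coanalytic set, so it has the Baire property. If every $G_x$ is comeager, we stop. Otherwise Lemma~\ref{lem.cat} gives $x\in\bbF_B$, an infinite $A_{n+1}\subseteq B'$ and $y\in\bbF_{B'\setminus A_{n+1}}$ such that $y+\bbF_{A_{n+1}}$ misses $G_x$. We then put $t_{n+1}=t_n+x+y$.

If the construction never stops, then $t=\lim_nt_n$ fails, for every $n$, to be $(n,B)$-good for the set $B$ of stage $n$. This is impossible, since $(A,t)$ lies in some $\cX_n$. So it stops at some stage $n$.

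Let $S$ consist of those $(x,T)\in\bbF_B\times\bbB$ such that, for comeager many $y\in\bbF_{B'}$, some $T'\in(R_n)_{t_n+x+y}$ satisfies $\|[\hat BT'-T]\|\leq C\gamma$. This set is analytic. The first implication holds because $G_x$ is comeager. For the second, take such a $y$ in $G_x$, which gives $\|[T]-\Phi[x]\|\leq2C\gamma=\varepsilon$.
\end{proof}

\begin{proposition}\label{prop.product}
Assume $\OCA$. Then $\Phi$ is of product form on some infinite set.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem.approx} with $\varepsilon=1/m$ to get infinite sets $B_1\supseteq B_2\supseteq\cdots$ and analytic sets $S_m$. Take an infinite $A$ with each $A\setminus B_m$ finite. For $x\in\bbF_A$ and $T\in\bbB$, we have $[T]=\Phi[x]$ if and only if $(x|B_m,T)\in S_m$ for all $m$. This relation is thus analytic. It has a Baire measurable selector $\Lambda_0$, which is continuous on a comeager set.

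By Lemma~\ref{lem.cat}, after shrinking $A$ we obtain a map $\Lambda(x)=\Lambda_0(t_0+x)-\Lambda_0(t_0)$ that is bounded and strictly continuous on $\bbF_A$, and satisfies $[\Lambda(x)]=\Phi[x]$.

Next we construct $A'=\{n_0<n_1<\cdots\}\subseteq A$, an element $t\in\bbF_{A\setminus A'}$ and integers $m_i$ such that, for $x,y\in t+\bbF_{A'}$:
\begin{itemize}
\item[(a)] if $x$ and $y$ agree outside $\{n_0,\dots,n_i\}$, then $\|(\Lambda(x)-\Lambda(y))(1-P_{m_i})\|\leq2^{-i}$;
\item[(b)] if $x$ and $y$ agree on $\{n_0,\dots,n_i\}$, then $\|(\Lambda(x)-\Lambda(y))P_{m_i}\|\leq2^{-i}$.
\end{itemize}
Suppose that $n_0,\dots,n_i$ and the part of $t$ below $n_i$ are chosen. Let $s,s'$ range over the finitely many ways to complete this part of $t$ at $n_0,\dots,n_i$. Each $\Lambda(s+v)-\Lambda(s'+v)$ is compact, so $\bbF_{A\setminus[0,n_i]}$ is the union over $m$ of the closed sets
\[
\{v:\|(\Lambda(s+v)-\Lambda(s'+v))(1-P_m)\|\leq2^{-i}\text{ for all }s,s'\}.
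\]
By the Baire category theorem one of them, say for $m=m_i$, contains a basic open set. Extending $t$ by the corresponding finite pattern secures (a). The map $x\mapsto\Lambda(x)P_{m_i}$ is uniformly continuous. So we secure (b) by taking $n_{i+1}$ far beyond this pattern and filling the gap in $t$ with zeros.

For $x\in\bbF_{A'}$ put $h(x)=\Lambda(t+x)-\Lambda(t)$, so that $[h(x)]=\Phi[x]$. Write $x^i=x|\{n_0,\dots,n_i\}$, and let
\[
\Delta_i=h(x^{i+1})-h(x^i)-h(x|\{n_{i+1}\})+h(0).
\]
This operator is compact. Two applications of (a) bound $\|\Delta_i(1-P_{m_i})\|$ by $2^{1-i}$, and two applications of (b) do the same for $\|\Delta_iP_{m_i}\|$. Hence $\sum_i\Delta_i$ is compact. Since $h(x^i)\to h(x)$ strictly, telescoping shows that $\sum_{n\in A'}h(x|\{n\})$ converges strictly to a lift of $\Phi[x]$.

For each $n$, the finitely many operators $h(x|\{n\})$ are compact. As $n\to\infty$ they tend to $0$ strictly, uniformly in $x$. We can therefore pass to an infinite $A''\subseteq A'$ and find disjoint finite intervals $J_n$ with
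\[
\sum_{n\in A''}\max_x\|h(x|\{n\})-P_{J_n}h(x|\{n\})P_{J_n}\|<\infty.
\]
For a contraction $a\in\cB(X_{I_n})$, choose a nearest point $a'\in F_n$, viewed in $\bbF_{\{n\}}$, and put $\alpha_n(a)=P_{J_n}h(a')P_{J_n}$. Since $\|a-a'\|\leq2^{-n}$, these maps witness product form on $A''$.
\end{proof}

\subsection{Gluing the blocks}

We use the following uniformization lemma twice. It is a metric version of a theorem of Todor\v{c}evi\'c \cite{To}. We include the proof, which is that of De Bondt and Vignati \cite[\S2]{DV}, to make clear that Martin's axiom is not needed.

\begin{lemma}\label{lem.unif}
Assume $\OCA$. Let $(M_{i,j},d)$, $i\leq j$, be separable metric spaces. Suppose that for each $g\in\cN$ we are given points $z_g(i,j)\in M_{i,j}$, $i\leq j\leq g(i)$, such that for all $g,h\in\cN$
\[
\lim_i\ \max_{i\leq j\leq\min(g(i),h(i))}d(z_g(i,j),z_h(i,j))=0.
\]
Then there are points $z(i,j)\in M_{i,j}$ such that for all $g\in\cN$
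\[
\lim_i\ \max_{i\leq j\leq g(i)}d(z_g(i,j),z(i,j))=0.
\]
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. Join $g$ and $h$ if $z_g$ and $z_h$ are more than $\varepsilon$ apart at some point of their common domain. This graph is open for the separable metrizable topology of coordinatewise convergence of $(g,z_g)$.

A clique of size $\aleph_1$ would have a $\leq^*$-bound $h\in\cN$. For uncountably many of its members $g$, a single $n$ would satisfy $g(i)\leq h(i)$ and $d(z_g(i,j),z_h(i,j))\leq\varepsilon/2$ for all $i\geq n$ and $j\leq g(i)$. By separability, two of these members agree below $n$, and their data with $i<n$ are $\varepsilon$-close. They are not joined, a contradiction.

So $\cN$ is a countable union of independent sets. One of them, $\mathcal G$, is $\leq^*$-cofinal. For all large $i$ the set $\{g(i):g\in\mathcal G\}$ is then unbounded. For these $i$, put $z^\varepsilon(i,j)=z_g(i,j)$ for some $g\in\mathcal G$ with $j\leq g(i)$. Comparing any $h\in\cN$ with a member of $\mathcal G$ that dominates it, we get
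\[
\limsup_i\ \max_{i\leq j\leq h(i)}d(z_h(i,j),z^\varepsilon(i,j))\leq\varepsilon.
\]
Since $h$ is arbitrary, $\limsup_i\sup_jd(z^\varepsilon(i,j),z^{\varepsilon'}(i,j))\leq\varepsilon+\varepsilon'$.

Let $\varepsilon_m=2^{-m}$. Choose $i_0<i_1<\cdots$ so that $z^{\varepsilon_l}(i,\cdot)$ and $z^{\varepsilon_m}(i,\cdot)$ are uniformly $3\varepsilon_l$-close whenever $l\leq m$ and $i\geq i_m$. Put $z(i,\cdot)=z^{\varepsilon_m}(i,\cdot)$ for $i_m\leq i<i_{m+1}$, and choose $z(i,\cdot)$ arbitrarily for $i<i_0$. For each $h$, the limit superior in the conclusion is then at most $4\varepsilon_l$ for every $l$.
\end{proof}

\begin{proposition}\label{prop.seq}
Assume $\OCA$. If $X,Y\in\cS$ and $\Phi\colon\cQ(X)\to\cQ(Y)$ is an isomorphism, then $X=Y$ and $\Phi$ is inner.
\end{proposition}

\begin{proof}
By Propositions~\ref{prop.product} and~\ref{prop.local}, we have $X=Y$, and $\Phi$ agrees with an inner automorphism on each $\cD[E]$. Using the partition into singletons, we may compose with an inner automorphism and assume that $\Phi$ fixes all diagonal classes. By Lemma~\ref{lem.JP}, $\Phi$ is then implemented on $\cD[E]$ by a diagonal operator $\lambda_E$. We can take its entries to be bounded and bounded away from zero. Put $r_E(i,j)=\lambda_E(j)/\lambda_E(i)$.

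Suppose that $i_n\leq j_n<i_{n+1}$, and that $i_n$ and $j_n$ lie in a common block of $E$ and also in a common block of $E'$. The operator that sends $e_{i_n}$ to $e_{j_n}$ and kills the other basis vectors belongs to $\cD[E]\cap\cD[E']$. Computing its image under $\Phi$ in both ways gives
\begin{equation}\label{eq.ratio}
r_E(i_n,j_n)-r_{E'}(i_n,j_n)\to0.
\end{equation}

For $g\in\cN$ fix an adapted partition $H$. If $i\in H_n$ and $i\leq j\leq g(i)$, put $z_g(i,j)=r_{E}(i,j)$ with $E=H^{n\bmod2}$. Passing to subsequences in \eqref{eq.ratio} verifies the hypothesis of Lemma~\ref{lem.unif}. The resulting scalars $z(i,j)$ satisfy, again by \eqref{eq.ratio},
\begin{equation}\label{eq.z}
\lim_k\ \max_{i\leq j\text{ in }E_k}|z(i,j)-r_E(i,j)|=0\qquad\text{for every partition }E.
\end{equation}

It follows that there are $c>0$ and $i_0$ with $c\leq|z(i,j)|\leq1/c$ for all $j\geq i\geq i_0$, and that
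\[
\delta_i:=\sup_{i\leq j\leq l}|z(i,j)z(j,l)-z(i,l)|\to0.
\]
Indeed, a failure of either statement would be witnessed on a sequence of disjoint intervals. These can be made blocks of a partition $E$, which contradicts \eqref{eq.z}.

Put $\lambda(i)=1/\lim_{l\to\cU}z(i,l)$ for $i\geq i_0$, and $\lambda(i)=1$ otherwise. Then $|z(i,j)-\lambda(j)/\lambda(i)|\leq\delta_i/c$ for $i\geq i_0$. By \eqref{eq.z}, the sequence $\lambda_E/\lambda$ differs by a null sequence from one that is constant on the blocks of $E$. Hence $[\lambda]$ implements $\Phi$ on every $\cD[E]$. By Lemma~\ref{lem.tri} it implements $\Phi$ on all of $\cQ(X)$.
\end{proof}

The second application of Lemma~\ref{lem.unif} will take us from $\ell_p$ to $L_p$.

\begin{proposition}\label{prop.module}
Assume $\OCA$. Let $1<p\leq2$, let $X$ be a complemented subspace of $L_p$, and let $Y$ be separable and reflexive. Suppose that $\Theta\colon\cQ(\ell_p,X)\to\cQ(\ell_p,Y)$ satisfies $\Theta(ba)=\Theta(b)a$ for all $b\in\cQ(\ell_p,X)$ and $a\in\cQ(\ell_p)$. For $b\in\cB(\ell_p,X)$ let $\tilde b$ be a lift of $\Theta[b]$. Then there is $w\in\cB(X,Y)$ with
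\[
\tilde be_m-wbe_m\to0\qquad\text{for all }b\in\cB(\ell_p,X).
\]
\end{proposition}

\begin{proof}
Composing with a projection onto $X$, we may assume $X=L_p$. Since $(e_m)$ is weakly null,
\begin{equation}\label{eq.mod}
\widetilde{ba}\,e_m-\tilde b\,ae_m\to0\qquad(a\in\cB(\ell_p)).
\end{equation}
In particular, the assignment $(be_m)_m\mapsto(\tilde be_m)_m$ commutes with passing to subsequences, up to null sequences.

The space $L_p$ has type $p$ and the Haar basis is unconditional. So vectors with disjoint Haar supports satisfy
\begin{equation}\label{eq.upper}
\Bigl\|\sum_mx_m\Bigr\|\leq c_p\Bigl(\sum_m\|x_m\|^p\Bigr)^{1/p}.
\end{equation}
Thus every bounded block sequence has the form $(be_m)_m$ for some $b\in\cB(\ell_p,X)$.

For $g\in\cN$ fix an adapted partition $H$ and put $J_n=H_n\cup H_{n+1}$. The first $2^k$ Haar functions span an isometric copy of $\ell_p^{2^k}$. So there are isometric embeddings $a_n\colon X_{J_n}\to\ell_p^{N_n}$ with left inverses $b_n$ of norm at most $2$. Identify $\ell_p$ with the $\ell_p$-sum of the spaces $\ell_p^{N_n}$. Applying \eqref{eq.upper} to even and odd $n$ separately, we see that the $b_n$ combine to an operator $b_g\in\cB(\ell_p,X)$. For $i\in H_n$ and $i\leq j\leq g(i)$, put
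\[
z_g(i,j)=\widetilde{b_g}\,a_n|_{X_{[i,j]}}\in\cB(X_{[i,j]},Y).
\]

Suppose that $be_m\in X_{[i_m,j_m]}$, where $j_m<i_{m+1}$ and $j_m\leq g(i_m)$. We claim that $\tilde be_m-z_g(i_m,j_m)be_m\to0$. It suffices to show this along a further subsequence of any given subsequence. So we may assume $i_m\in H_{n_m}$ with $n_0<n_1<\cdots$. The vectors $a_{n_m}be_m$ are then bounded and disjointly supported in $\ell_p$. Hence $ae_m=a_{n_m}be_m$ defines $a\in\cB(\ell_p)$ with $b=b_ga$, and the claim is \eqref{eq.mod}.

Testing on block sequences of unit vectors, we see from the claim that the $z_g$ satisfy the hypothesis of Lemma~\ref{lem.unif} for the operator norm. We obtain operators $z(i,j)\in\cB(X_{[i,j]},Y)$ such that
\begin{equation}\label{eq.block}
\tilde be_m-z(i_m,j_m)be_m\to0\quad\text{whenever }be_m\in X_{[i_m,j_m]}\text{ and }j_m<i_{m+1}.
\end{equation}
It follows that the norms $\|z(i,j)\|$ are uniformly bounded for large $i$, and that
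\[
\delta_i:=\sup_{i\leq i'\leq j'\leq j}\bigl\|z(i,j)|_{X_{[i',j']}}-z(i',j')\bigr\|\to0.
\]
Indeed, a failure of either statement gives a block sequence of unit vectors that contradicts \eqref{eq.block}.

For large $i$, let $w_i$ be the weak operator limit of $z(i,j)P_{[i,j]}$ as $j\to\cU$. On $X_{[i',j']}$ with $i\leq i'$, it differs from $z(i',j')$ by at most $\delta_i$. So for $i\leq i'$, the restriction of $w_i-w_{i'}$ to $X_{[i',\infty)}$ has norm at most $\delta_i+\delta_{i'}$. Therefore $([w_i])_i$ is a Cauchy sequence in $\cQ(X,Y)$. Let $[w]$ be its limit.

If $(be_m)_m$ is a block sequence in the unit ball, then \eqref{eq.block} gives
\[
\limsup_m\|\tilde be_m-wbe_m\|\leq\delta_i+\|[w-w_i]\|
\]
for all large $i$, so the left side is $0$. For general $b$, the sequence $(be_m)_m$ is weakly null. By (B1), every subsequence has a further subsequence that is an absolutely summable perturbation of a block sequence. Such a perturbation changes the associated operator by a compact one, and the conclusion follows.
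\end{proof}

\subsection{Main result}

It remains to find the corner $\cQ(\ell_p)$ on both sides of a given isomorphism.

\begin{lemma}\label{lem.simple}
Let $Y$ be an infinite-dimensional complemented subspace of $L_q$, $1<q<\infty$. If $\cQ(Y)$ is simple, then $Y$ is isomorphic to $\ell_q$ or to $\ell_2$.
\end{lemma}

\begin{proof}
By (B3), $Y$ contains a complemented copy of $\ell_r$ with $r\in\{q,2\}$. The operators on $Y$ that factor through $\ell_r$ form an ideal. It contains the finite rank operators and is not contained in $\cK(Y)$. By simplicity it contains a Fredholm operator, and hence the identity. So $Y$ is isomorphic to a complemented subspace of $\ell_r$, and (B2) applies.
\end{proof}

\begin{theorem}\label{th.main}
Assume $\OCA$. For $X,Y\in\cC$, every isomorphism $\Phi\colon\cQ(X)\to\cQ(Y)$ is trivial.
\end{theorem}

\begin{proof}
If one of the spaces is isomorphic to a member of $\cS$, then so is the other, by (B2) and Lemma~\ref{lem.simple}. In that case Proposition~\ref{prop.seq} applies.

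Otherwise $X$ and $Y$ are complemented in $L_p$ and $L_q$ respectively, and $p\neq2$. Taking adjoints turns $\Phi$ into an isomorphism $\cQ(X^*)\to\cQ(Y^*)$, which is trivial if and only if $\Phi$ is. So we may assume $p<2$.

By (B3) there are $\iota\colon\ell_p\to X$ and $\kappa\colon X\to\ell_p$ with $\kappa\iota=1$. The spectrum of a lift of the idempotent $\Phi[\iota\kappa]$ can accumulate only at $0$ and $1$. Hence a Riesz projection lifts this idempotent. If $Y_0$ is the range of that projection, then $\Phi$ restricts to an isomorphism of corners $\cQ(\ell_p)\to\cQ(Y_0)$. By Lemma~\ref{lem.simple}, $Y_0$ is isomorphic to $\ell_q$ or $\ell_2$. Proposition~\ref{prop.seq} now shows that $q=p$ and that the restriction is trivial. Thus there are $\iota'\in\cQ(\ell_p,Y)$ and $\kappa'\in\cQ(Y,\ell_p)$ with
\[
\kappa'\iota'=1,\qquad\Phi([\iota]a[\kappa])=\iota'a\kappa'\quad(a\in\cQ(\ell_p)).
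\]

Define $\Theta\colon\cQ(\ell_p,X)\to\cQ(\ell_p,Y)$ by $\Theta(b)=\Phi(b[\kappa])\iota'$. It has the inverse $b'\mapsto\Phi^{-1}(b'\kappa')[\iota]$, and
\[
\Theta(tba)=\Phi(t)\Theta(b)a\qquad(t\in\cQ(X),\ a\in\cQ(\ell_p)).
\]
Proposition~\ref{prop.module}, applied to $\Theta$ and $\Theta^{-1}$, gives operators $w\colon X\to Y$ and $w'\colon Y\to X$. If $[S]=\Phi[T]$, then for every $b\in\cB(\ell_p,X)$ we get
\[
(Sw-wT)be_m\to0\qquad\text{and}\qquad(w'w-1)be_m\to0.
\]
Let $f$ be a projection of $L_p$ onto $X$. By \eqref{eq.upper}, the image under $f$ of any bounded block sequence has the form $(be_m)_m$. So (B1) shows that $(Sw-wT)f$ and $(w'w-1)f$ are compact. By symmetry $ww'-1$ is compact as well. Hence $w$ is Fredholm and $\Phi[T]=[w][T][w]^{-1}$.
\end{proof}

\begin{corollary}\label{cor.main}
Assume $\OCA$ and let $X,Y\in\cC$.
\begin{enumerate}
\item Every automorphism of $\cQ(X)$ is inner.
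\item The algebras $\cQ(X)$ and $\cQ(Y)$ are isomorphic if and only if $X$ and $Y$ are isomorphic.
\end{enumerate}
\end{corollary}

\begin{proof}
Only (2) needs comment. A Fredholm operator gives $X\oplus\bbC^m\cong Y\oplus\bbC^n$ for some $m,n$. Both spaces contain a complemented copy of a member of $\cS$, so they absorb finite-dimensional summands.
\end{proof}

For each $p\neq2$ there are uncountably many isomorphism types of complemented subspaces of $L_p$ \cite{BRS}. Under $\OCA$, their Calkin algebras distinguish all of them. Some hypothesis beyond $\ZFC$ is needed for (1).

\begin{theorem}\label{th.CH}
Assume $\CH$. For every $X\in\cC$, the algebra $\cQ(X)$ has $2^{\aleph_1}$ automorphisms, of which only $\aleph_1$ are inner.
\end{theorem}

\begin{proof}
Write $X=fZ$, where $Z$ is $c_0$ or $L_p$ and $f$ is a projection. For $g\in\cN$, let $V_g$ be the vector space of real sequences $\varphi$ with
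\[
\lim_i\ \max_{i\leq j\leq g(i)}|\varphi(j)-\varphi(i)|=0.
\]
If $g\leq^*h$, then $V_h\subseteq V_g$. Let $D_\varphi$ be the diagonal operator on $Z$ with entries $\exp(\mathrm i\varphi(n))$. Say that $g$ \emph{controls} $T\in\cB(Z)$ if $[D_\varphi]$ commutes with $[T]$ for all $\varphi\in V_g$. We need two observations.

First, every $T$ is controlled by some $g$. Take $H$ from Lemma~\ref{lem.tri} and put $g(i)=\max H_{n+1}$ for $i\in H_n$. For $\varphi\in V_g$, the operator $D_\varphi$ is a compact perturbation of some $D=\sum_n\mu_nP_{H_n}$ with $\mu_{n+1}-\mu_n\to0$. Then $DT_s-T_sD=T_s\sum_n(\mu_{n+s}-\mu_n)P_{H_n}$ is compact.

Second, for every $g$ there are $\psi\in V_g$ and $S=fSf$ such that $[D_\psi]$ and $[S]$ do not commute. Let $(x_m)$ be the unit vector basis of a complemented copy in $X$ of a member of $\cS$. Passing to a subsequence, we have $x_m-y_m\to0$ for a block sequence $(y_m)$ in $Z$. Choose $H$ adapted to $g$ so that each block contains the support of some $y_m$. Let $\psi$ equal $t_n$ on $H_n$, where $t_{n+1}-t_n\to0$ and $(t_n)$ takes each of the values $0$ and $\pi$ infinitely often. Then $\psi\in V_g$. Moreover, $D_\psi x_m-x_m\to0$ along one infinite set of indices, and $D_\psi x_m+x_m\to0$ along another. Let $S$ map the vectors $x_m$ of the first set bijectively to those of the second.

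Using $\CH$, choose a $\leq^*$-increasing sequence $(g_\xi)_{\xi<\omega_1}$ in $\cN$, together with pairs $(\psi_\xi,S_\xi)$ as above for $g_\xi$. We arrange that $g_0$ controls $f$, that $g_{\xi+1}$ controls $S_\xi$, and that every operator on $Z$ is controlled by some $g_\xi$.

We construct $\varphi_s$ for $s\in2^{<\omega_1}$ so that $\varphi_t-\varphi_s\in V_{g_\xi}$ whenever $s\in2^\xi$ and $t$ extends $s$. Put $\varphi_\emptyset=0$. For $s\in2^\xi$ put $\varphi_{s0}=\varphi_s$ and $\varphi_{s1}=\varphi_s+\psi_\xi$.

For $s$ of limit length, take $\xi_0<\xi_1<\cdots$ cofinal in that length. Write $\varphi^k=\varphi_{s|\xi_k}$ and $\chi_k=\varphi^{k+1}-\varphi^k$. Choose $m_0<m_1<\cdots$ so that $|\chi_k(j)-\chi_k(i)|\leq2^{-k}$ whenever $l\leq k$ and $m_k\leq i\leq j\leq g_{\xi_l}(i)$. The sequence
\[
\chi_k'(n)=\chi_k(\max(n,m_k))-\chi_k(m_k)
\]
satisfies the same bound for all $i$. It vanishes below $m_k$, and $\chi_k'-\chi_k$ is eventually constant. So $\varphi_s=\varphi^0+\sum_k\chi_k'$ is defined, and $\varphi_s-\varphi^l\in V_{g_{\xi_l}}$ for all $l$, as required.

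For $r\in2^{\omega_1}$, the class $[D_{\varphi_{r|\xi}}TD_{\varphi_{r|\xi}}^{-1}]$ is independent of $\xi$ once $g_\xi$ controls $T$. This defines an endomorphism $\Phi_r$ of $\cQ(Z)$, whose inverse is obtained from the sequences $-\varphi_{r|\xi}$. It fixes $[f]$, so it restricts to an automorphism of $\cQ(X)$. If $r$ and $r'$ first differ at $\xi$, then $\Phi_r[S_\xi]\neq\Phi_{r'}[S_\xi]$. Finally, $\cB(X)$ has cardinality $2^{\aleph_0}=\aleph_1$. This bounds both the number of inner automorphisms and the size of $\cQ(X)$.
\end{proof}

\section{Open problems and remarks}

\begin{question}
Are all automorphisms of the Calkin algebras of $\ell_1$, $L_1$ and $C[0,1]$ inner, either under $\OCA$ or in $\ZFC$?
\end{question}

\begin{question}
Does $\CH$ give non-isomorphic complemented subspaces of $L_p$ with isomorphic Calkin algebras?
\end{question}

\begin{question}
Does Lemma~\ref{lem.stab} hold without fixing $k$? That is, for $p\neq2$, is a bounded, almost linear and almost multiplicative map on the unit ball of $\cB(\ell_p^k)$, with values in $\cB(\ell_p^m)$, close to a homomorphism, uniformly in $k$ and $m$?
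\end{question}

\begin{remark}
For $p\neq2$ the algebra $\cQ(L_p)$ is not semisimple, so \cite{Jo} does not apply to it. The proof of Theorem~\ref{th.main} uses continuity only on the simple corner $\cQ(\ell_p)$. Continuity of the whole isomorphism is part of the conclusion.
\end{remark}

\end{document}
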